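\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\bs}[1]{\mathbf{\Sigma}^0_{#1}}
\newcommand{\bp}[1]{\mathbf{\Pi}^0_{#1}}
\newcommand{\bd}[1]{\mathbf{\Delta}^0_{#1}}
\newcommand{\BC}[1]{\mathsf{BC}(\bs{#1})}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\lang}{\mathrm{L}}
\newcommand{\dL}{\mathtt{L}}
\newcommand{\dR}{\mathtt{R}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Gp}{\mathcal{G}^{\mathrm{per}}}
\newcommand{\val}{\mathsf{val}}
\newcommand{\cp}{^{\mathrm{c}}}
\newcommand{\EXP}{\textsc{ExpTime}}

\title{Regular tree languages below the third level of the Borel hierarchy}
\author{Claude}
\date{Autonomous unpublished manuscript}

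\begin{document}

\begin{abstract}
We characterise by identities the regular languages of infinite trees that belong to the Borel class $\bd3$, and those that belong to the class $\BC2$ of Boolean combinations of $\bs2$ sets. Both membership problems are \EXP-complete. This lifts the theorems of Boja\'nczyk, Cavallari, Place, and Skrzypczak by one Borel level and answers their question about $\bd3$. No further lifting is possible: for $3\le n<\omega$, membership in $\BC n$ and in $\bd{n+1}$ is undecidable. Separability is undecidable already for $\BC1$.
\end{abstract}

\maketitle

\section{Introduction}

Regular languages of infinite trees occur at every finite level of the Borel hierarchy~\cite{Sku93}, and some are not Borel at all. One would like to read the position of a language in this hierarchy off an automaton that recognises it. An algorithm that decides whether a given regular language lies in a class $\Gamma$ is called an \emph{effective characterisation} of $\Gamma$.

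Boja\'nczyk, Cavallari, Place, and Skrzypczak~\cite{BCPS19}, extending \cite{BP12,FM14}, gave effective characterisations of the class $\BC1$ of Boolean combinations of open sets and of the class $\bd2$. Two identities in the syntactic algebra describe $\BC1$, and one of them alone describes $\bd2$. They showed that their algebra by itself is too weak for higher classes, and asked whether it can be enriched so as to give an equational characterisation of $\bd3$ \cite[Section~7]{BCPS19}.

\subsection*{Contribution of this article}
We determine for which finite $n$ the classes $\BC n$ and $\bd{n+1}$ have effective characterisations. The case $n=1$ is the one treated in~\cite{BCPS19}.

\begin{thm}\label{thm:intro}
Consider the problems of deciding whether the language of a given non-deterministic parity tree automaton belongs to $\BC n$, and whether it belongs to $\bd{n+1}$.
\begin{enumerate}
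\item For $n=2$ both problems are \EXP-complete.
\item For $3\le n<\omega$ both problems are undecidable.
\end{enumerate}
\end{thm}

The first item is the main result. It follows from Theorem~\ref{thm:main}, in which three identities describe $\BC2$ and two of them describe $\bd3$. As in~\cite{BCPS19}, the identities have side conditions, and the required enrichment of the algebra consists of three computable relations that express these conditions. The input language is not assumed to be Borel, and all proofs are in ZFC.

The second item rests on a result of independent interest: it is undecidable whether two disjoint regular languages can be \emph{separated} by a set in $\BC1$ (Corollary~\ref{cor:sep}). So the main theorem of~\cite{BCPS19} does not extend from membership to separation.

\subsection*{Related work}
Topological complexity is well understood for $\omega$-words~\cite{Wag79} and for deterministic tree automata~\cite{NW03,Mur08}, and Borelness is decidable for B\"uchi tree automata~\cite{SW16}. For unrestricted input, the highest Borel classes with a published effective characterisation are, to our knowledge, $\bs2$ and $\bp2$, treated by Cavallari, Michalewski, and Skrzypczak~\cite{CMS17}. Separability by deterministic and by game automata is decidable~\cite{CS21}.

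We use several earlier ideas. The game of Section~\ref{sec:game}, in which runs are restarted, extends the approach of~\cite{CMS17}; the case $n=1$ of Proposition~\ref{prop:chain} is a form of their result. Our chains are analogues of those in~\cite{Wag79,PZ14}. From~\cite{BCPS19} we take the algebra, the shape of the first two identities, and the plan of locating alternation on one branch; Lemma~\ref{lem:split} adapts their Ramsey argument for strategy matrices. Section~\ref{sec:undec} uses Mayr's device of restarting a lossy counter machine on a fixed budget~\cite{May03}, and stores counters in the coordinates of a tuple, in the spirit of the constructions of McKenzie and Mar\'oti~\cite{Mar07}.

\subsection*{Structure}
Section~\ref{sec:basic} fixes the notation. Section~\ref{sec:game} introduces the games, and Section~\ref{sec:algebra} the algebra with its three relations. Section~\ref{sec:main} states and proves the characterisations. Section~\ref{sec:undec} contains the undecidability results.

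\section{Basic notions}\label{sec:basic}

\subsection{Trees and automata}
A \emph{tree} over a finite alphabet $A$ is a map $t\colon\{\dL,\dR\}^*\to A$. The set of trees is $\Tr_A$, or just $\Tr$. The subtree of $t$ in a node $\nu$ is $t.\nu$. The \emph{$k$-prefix} of $t$ is its restriction to the nodes of depth less than $k$. The sets of trees with a given $k$-prefix form a basis of a compact topology on $\Tr$.

An \emph{automaton} is a non-deterministic parity tree automaton; see~\cite{Tho97} for the background, including the equivalence with monadic second-order logic. By adding a rejecting sink, we assume that every state has a transition over every letter. A \emph{run} is any labelling of a tree by states that respects the transitions. It is \emph{accepting} if on each branch the greatest priority seen infinitely often is even. We write $\lang(q)$ for the set of trees accepted from a state $q$. A \emph{$k$-run} is the restriction of a run to the nodes of depth at most $k$. The set of $k$-runs on $t$ depends only on the $k$-prefix of $t$.

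\subsection{The Borel hierarchy}
A set \emph{separates} $X$ from $Y$ if it contains $X$ and is disjoint from $Y$. Hardness and completeness refer to continuous reductions; a $\bs n$-hard set is not in $\bp n$, and dually. We use the following facts from \cite[Sections 22 and 23.A]{Kec95}.
\begin{enumerate}
\item[(B1)] A set is in $\BC2$ if and only if it has the form $\bigcup_{j\text{ odd}}(U_j\setminus U_{j+1})$ for some $\bs2$ sets $\Tr=U_0\supseteq\dots\supseteq U_{n+1}=\emptyset$.
\item[(B2)] The set $\{y\in2^\omega\mid\liminf y=0\}$ is $\bp2$-complete.
\item[(B3)] The following subsets of $(2^\omega)^\omega$ are $\bs3$-complete:
\[
\mathsf{Fin}=\{(z_s)_s\mid z_s=1^\omega\text{ for only finitely many }s\},\qquad
\mathsf{Some}=\{(y_l)_l\mid\exists l\ \liminf y_l=0\}.
\]
\item[(B4)] If $Y$ is $\bs n$-hard then $Y^\omega$ is $\bp{n+1}$-hard.
\end{enumerate}

\section{The game for differences of $\bs2$ sets}\label{sec:game}

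\begin{defi}
A sequence $(L_0,\dots,L_n)$ of sets of trees is a \emph{chain} if there is a continuous $f\colon\{0,\dots,n\}^\omega\to\Tr$ with $f(x)\in L_{\liminf x}$ for all $x$. A \emph{sieve} for this sequence consists of $\bs2$ sets $U_0,\dots,U_{n+1}$ with $U_0=\Tr$, $U_{n+1}=\emptyset$, and $U_j\cap L_j\subseteq U_{j+1}$ for all $j\le n$.
\end{defi}

Chains are closed under removing and duplicating entries, because $\liminf$ commutes with non-decreasing maps.

\begin{lem}\label{lem:sieve}
A chain has no sieve. Two sets $X,Y$ are separable by a set in $\BC2$ if and only if some finite alternating sequence $(X,Y,X,\dots)$ has a sieve.
\end{lem}

\begin{proof}
Suppose that $f$ witnesses a chain and that $(U_j)_j$ is a sieve. We find finite words $w_j$ such that $f$ maps $w_j\{j,\dots,n\}^\omega$ into $U_j$, starting from the empty word $w_0$. The sequences with $\liminf$ equal to $j$ are comeagre in $w_j\{j,\dots,n\}^\omega$, and they belong to the $\bs2$ set $f^{-1}(U_{j+1})$. By Baire's theorem this set contains some $w_{j+1}\{j,\dots,n\}^\omega$. For $j=n$ this contradicts $U_{n+1}=\emptyset$.

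A sieve remains a sieve when each $U_j$ is replaced by $U_0\cap\dots\cap U_j$. For a decreasing sequence, being a sieve for $(X,Y,X,\dots)$ means exactly that $\bigcup_{j\text{ odd}}(U_j\setminus U_{j+1})$ separates $X$ from $Y$. Now apply (B1).
\end{proof}

Let $\bar s=(s_0,\dots,s_n)$ be states of an automaton. The game $\G(\bar s)$ is played by Alternator and Constrainer. A position is a triangular array of states $P[j,m]$ for $0\le j\le m\le n$; here $j$ is the \emph{row} and $m$ is the \emph{column}. Initially $P[j,m]=s_m$. A round goes as follows.
\begin{enumerate}
\item Alternator chooses a letter $a$ and, for each entry, a transition $(P[j,m],a,P_\dL[j,m],P_\dR[j,m])$.
\item Constrainer chooses a \emph{move} $(d,x)$, consisting of a direction $d$ and a \emph{reset} $x\in\{0,\dots,n\}$. The next position is $P'[j,m]=P_d[\min(j,x),m]$.
\end{enumerate}
Thus a reset $x$ overwrites all rows $j>x$ by row $x$. Let $\ell$ be the $\liminf$ of the resets in a play. Alternator wins if the sequence of entries $[\ell,\ell]$ satisfies the parity condition.

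If $s_m=s_{m+2}$ for all $m$, we also consider the \emph{periodic variant} $\Gp(\bar s)$. In it Alternator must choose the same transition for $[j,m]$ and $[j,m+2]$ whenever $j<m$. These two entries then remain equal throughout the play.

Both games have finite arenas and prefix-independent $\omega$-regular winning conditions. Hence one of the players has a finite-memory winning strategy~\cite{BL69}. Given such a strategy, a \emph{configuration} is a pair of a position and a memory state that is reachable under it. The strategy wins from every configuration.

\subsection{Strategies of Alternator}\label{ssec:alt}
Fix a finite-memory winning strategy of Alternator. A configuration $\gamma$ has entries $\gamma[j,m]$. It determines a letter and, for each move, a successor $\gamma\cdot(d,x)$. Put $\gamma_d=\gamma\cdot(d,n)$. The configurations $\gamma\cdot(d,x)$ and $\gamma_d$ agree in all rows $j\le x$. For a sequence of resets $x=x_1x_2\cdots$, let $T_\gamma(x)$ be the tree whose node $d_1\cdots d_k$ carries the letter of $\gamma\cdot(d_1,x_1)\cdots(d_k,x_k)$.

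\begin{lem}\label{lem:eval}
The map $T_\gamma$ is continuous, and $T_\gamma(x)\in\lang(\gamma[\min x,\liminf x])$.
\end{lem}

\begin{proof}
Continuity is clear. Let $\ell=\liminf x$ and $j_k=\min_{i>k}x_i$. Label each node of depth $k$ by the entry $[j_k,\ell]$ of its configuration. This is a run, since $j_k=\min(j_{k+1},x_{k+1})$. It is accepting, since $j_k=\ell$ for large $k$ and every branch is a play won by Alternator.
\end{proof}

\subsection{Strategies of Constrainer}
Fix a finite-memory winning strategy of Constrainer in $\G(\bar s)$ or $\Gp(\bar s)$. In the periodic variant, all tuples of states or of runs in this subsection are required to have period~$2$.

Let $0\le j\le n+1$ and $\bar r=(r_j,\dots,r_n)$. A configuration is \emph{$(j,\bar r)$-fresh} if its entry $[i,m]$ is $r_m$ whenever $j\le i\le m$. Let $C_j(\bar r)$ be the set of trees $t$ for which there exist
\begin{itemize}
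\item a $(j,\bar r)$-fresh configuration, and
\item runs on $t$ from its entries in the rows $i<j$, obeying the periodicity rule if there is one,
\end{itemize}
with the following property. Suppose that, from this configuration, Alternator plays the letters of $t$ and the transitions of these runs along the branch chosen by Constrainer. Then, whatever legal transitions he uses in the rows $i\ge j$, Constrainer never plays a reset smaller than $j$.

A failure of this property is visible on a finite part of the tree and the runs. The space of runs is compact and there are finitely many configurations, so $C_j(\bar r)$ is closed. Clearly $C_0(\bar s)=\Tr$ and $C_{n+1}()=\emptyset$.

Let $U_j(\bar r)$ be the set of trees $t$ such that for every tuple $\bar\rho$ of runs on $t$ from $\bar r$ there is a node $\nu$ with $t.\nu\in C_j(\bar\rho(\nu))$. By compactness, for a given $t$ the depth of $\nu$ can be bounded independently of $\bar\rho$. So $U_j(\bar r)$ is a countable union of closed sets of the form
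\begin{equation}\label{eq:piece}
\{t\mid t\text{ has the $k$-prefix }p,\text{ and }t.\nu_{\bar\rho}\in C_j(\bar\rho(\nu_{\bar\rho}))\text{ for all }\bar\rho\},
\end{equation}
where $\bar\rho$ ranges over the tuples of $k$-runs on $p$ from $\bar r$, and each $\nu_{\bar\rho}$ is a fixed node of depth at most $k$. In particular $U_j(\bar r)\in\bs2$. Also $U_0(\bar s)=\Tr$ and $U_{n+1}()=\emptyset$.

\begin{lem}\label{lem:step}
For $j\le n$ we have $C_j(r_j,\dots,r_n)\cap\lang(r_j)\subseteq U_{j+1}(r_{j+1},\dots,r_n)$.
\end{lem}

\begin{proof}
Let $t$ be a counterexample. Take a configuration and runs witnessing $t\in C_j(\bar r)$, and an accepting run $\rho_j$ from $r_j$. Take also runs $\bar\rho=(\rho_{j+1},\dots,\rho_n)$ from $(r_{j+1},\dots,r_n)$ such that $t.\nu\notin C_{j+1}(\bar\rho(\nu))$ for all $\nu$. Alternator plays the letters of $t$, the witnessing runs in the rows $i<j$, and the runs $\rho_j,\dots,\rho_n$ in row $j$. Then no reset smaller than $j$ occurs.

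At the start, and after each reset $j$, the configuration is $(j+1,\bar\rho(\nu))$-fresh, where $\nu$ is the current node. As $t.\nu\notin C_{j+1}(\bar\rho(\nu))$, Alternator can play in the rows $i>j$ so that a reset at most $j$, hence equal to $j$, eventually occurs. Repeating this gives a play in which the $\liminf$ of the resets is $j$ and the entry $[j,j]$ follows $\rho_j$. Alternator wins it, a contradiction.
\end{proof}

\subsection{Chains and separation}

\begin{prop}\label{prop:chain}
The following are equivalent: (1) $(\lang(s_0),\dots,\lang(s_n))$ is a chain; (2) this sequence has no sieve; (3) Alternator wins $\G(\bar s)$.
\end{prop}

\begin{proof}
Lemmas~\ref{lem:eval} and~\ref{lem:sieve} give $3\Rightarrow1\Rightarrow2$. If Constrainer wins, we claim that the sets $U_j=U_j(s_j,\dots,s_n)$ form a sieve. Let $t\in U_j$ have an accepting run $\rho_j$ from $s_j$, and let $\bar\rho$ be any runs on $t$ from $(s_{j+1},\dots,s_n)$. For some node $\nu$ we have $t.\nu\in C_j(\rho_j(\nu),\bar\rho(\nu))$, and so $t.\nu\in U_{j+1}(\bar\rho(\nu))$ by Lemma~\ref{lem:step}. Hence $t.\nu'\in C_{j+1}(\bar\rho(\nu'))$ for some $\nu'$. This shows $t\in U_{j+1}$.
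\end{proof}

\begin{cor}\label{cor:refine}
Let $X_i,Y_j$ be finitely many regular languages. If $(\bigcup_iX_i,\bigcup_jY_j)$ is a chain, then so is some $(X_i,Y_j)$.
\end{cor}

\begin{proof}
A sieve for a pair amounts to a $\bs2$ separator, and $\bs2$ is closed under finite unions and intersections.
\end{proof}

\begin{prop}\label{prop:per}
If $n\ge1$ and Constrainer wins $\Gp(\bar s)$, then some $\bd3$ set separates $\lang(s_0)$ from $\lang(s_1)$.
\end{prop}

\begin{proof}
Call $X,Y$ \emph{separable on} $Z$ if some $\bd3$ set separates $X\cap Z$ from $Y\cap Z$. This is symmetric in $X,Y$. It passes from closed sets $Z_0,Z_1,\dots$ to their union: use the $i$th separator on $Z_i\setminus\bigcup_{i'<i}Z_{i'}$, and note that the resulting set and its complement are both in $\bs3$.

We prove for $j=n-1,\dots,0$ and all $2$-periodic $\bar r=(r_j,\dots,r_n)$ that $\lang(r_j),\lang(r_{j+1})$ are separable on $C_j(\bar r)$ and on $U_j(\bar r)$. The case $j=0$ gives the proposition.

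First, they are separable on $Z=U_{j+1}(r_{j+1},\dots,r_n)$. For $j<n-1$ this is the inductive assumption, as $r_{j+2}=r_j$. For $j=n-1$ the set $Z$ is disjoint from $\lang(r_n)$, because $C_n(q)\cap\lang(q)=\emptyset$ for every state $q$ by Lemma~\ref{lem:step}. Intersect a separator on $Z$ with $Z$. By Lemma~\ref{lem:step} the result is a separator $S(\bar r)$ on $C_j(\bar r)$.

It remains to find a separator on each set~\eqref{eq:piece}. A $2$-periodic tuple $\bar\rho$ is just a pair $(\rho,\rho')$ of $k$-runs from $r_j$ and $r_{j+1}$. Take
\[
\bigcup_\rho\bigcap_{\rho'}\{t\mid t.\nu_{\bar\rho}\in S(\bar\rho(\nu_{\bar\rho}))\}.
\]
Let $t$ lie in~\eqref{eq:piece}. If $t\in\lang(r_j)$, choose $\rho$ from an accepting run to see that $t$ belongs to this set. If $t\in\lang(r_{j+1})$, choose $\rho'$ from an accepting run to see that it does not.
\end{proof}

\section{The algebra on trees}\label{sec:algebra}

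\subsection{The syntactic algebra}
We recall what we need from~\cite[Section~4]{BCPS19}. Fix a regular language $L\subseteq\Tr_A$. A \emph{multicontext} is a tree in which some subtrees, possibly infinitely many, are replaced by leaves called \emph{ports}. A \emph{context} is a multicontext with exactly one port, which here is never the root. A \emph{context environment} is a tree with any number of additional unary nodes, into which a context can be inserted.

Trees $t,t'$ have the same \emph{type} if $D[t]\in L\Leftrightarrow D[t']\in L$ for all multicontexts $D$, the tree being put in every port. Contexts $C,C'$ have the same type if $E[C]\in L\Leftrightarrow E[C']\in L$ for all environments $E$. We identify a type with the set of its members. The sets $H_L$ of tree types and $V_L$ of context types are finite. Composition makes $V_L$ a semigroup acting on $H_L$, and infinite iteration induces a map $v\mapsto v^\infty\in H_L$ with $u(vu)^\infty=(uv)^\infty$ and $vv^\infty=v^\infty$. A letter $a$ and tree types $h,h'$ determine types $a(\Box,h')$, $a(h,\Box)$, and $a(h,h')$. We write $V_L^1$ for $V_L$ with a unit added, and fix $\sharp\ge1$ such that every $v^\sharp$ is idempotent.

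Fix an automaton for $L$. The \emph{profile} of a tree is the set of states from which it is accepted. The profile of a context is the set of triples $(q,i,q')$ such that some run, accepting on all infinite branches, has $q$ in the root, $q'$ in the port, and greatest priority $i$ between them. The profile determines the type. The algebra, together with the map from profiles to types, is computable in exponential time \cite[Subsection~4.3]{BCPS19}.

\begin{lem}\label{lem:subst}
The type of a tree or context obtained by plugging possibly different trees into the ports of a multicontext depends only on the multicontext and on their types. If all contexts $C_i$ have type $e$, then $C_0C_1\cdots$ has type $e^\infty$.
\end{lem}

\begin{proof}
We compare two substitutions inside an arbitrary testing multicontext or environment. Replacing all the plugged objects simultaneously by objects of the same profiles preserves membership in $L$, as one can replace the corresponding parts of a run. So we may assume that each substitution uses finitely many different objects. Group the places according to the pair of objects that the two substitutions put there. There are finitely many groups, and changing one group at a time preserves membership in $L$ by the definition of a type.
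\end{proof}

\subsection{Three relations on types}
A \emph{template} is a tree over $A\sqcup\{\Box,\blacksquare\}$ in which the nodes with labels in $A$ form a non-empty prefix-closed set. It represents the multicontext whose ports are the minimal nodes outside this set. A port is \emph{dead} if its subtree contains $\blacksquare$, and \emph{live} otherwise. We identify contexts with the templates that have a single port, which is live. Context types thus become regular tree languages. The operations of composing, plugging, and inserting into an environment are continuous.

The first relation is that of being a chain of types. The other two are as follows.

\begin{defi}
A quadruple $(X_0,X_1;Y_0,Y_1)$ of sets of trees is a \emph{square} if there is a continuous $F\colon2^\omega\times2^\omega\to\Tr$ such that
\[
F(z,y)\in X_{\liminf y}\ \text{ if }z=1^\omega,\qquad F(z,y)\in Y_{\liminf y}\ \text{ if }z\ne1^\omega.
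\]
\end{defi}

\begin{defi}\label{def:nest}
A pair $(e,g)\in V_L\times H_L$ is \emph{nesting} if there is a chain $(h_0,h_1)$ of tree types for which the following sets form a square $(X_0,X_1;Y_0,Y_1)$:
\begin{itemize}
\item $X_0$: the templates with no live port that yield type $g$ when $h_0$ is put in all ports;
\item $X_1$: the templates with exactly one live port that yield the context type $e$ when $h_1$ is put in all dead ports;
\item $Y_i$, for $i=0,1$: the templates that yield type $h_i$ when $h_i$ is put in all ports.
\end{itemize}
\end{defi}

\subsection{Computing the relations}

\begin{lem}\label{lem:square}
Let $Y_i=\lang(s_i)$ for $i=0,1$. Let $K$ be the set of trees having runs $\rho_0,\rho_1$ from $s_0,s_1$ such that $(\lang(\rho_0(\nu)),\lang(\rho_1(\nu)))$ is a chain for every node $\nu$. Then $(X_0,X_1;Y_0,Y_1)$ is a square if and only if $(X_0\cap K,X_1\cap K)$ is a chain.
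\end{lem}

\begin{proof}
We first show that $t\in K$ if and only if $(Y_0\cap N,Y_1\cap N)$ is a chain for every basic neighbourhood $N$ of $t$. Let $N$ be given by the $k$-prefix of $t$. If $t\in K$, plug witnesses for the chains in the nodes of depth $k$ into this prefix. Conversely, $Y_i\cap N$ is the finite union, over the $k$-runs $\rho$ from $s_i$, of the sets of trees in $N$ on which $\rho$ extends to an accepting run. By Corollary~\ref{cor:refine} two such sets form a chain. Passing to subtrees, we see that the two $k$-runs satisfy the condition defining $K$ up to depth $k$. As $k$ is arbitrary, compactness gives $t\in K$.

Suppose that $F$ witnesses the square. Then $F(1^\omega,y)\in K$ for every $y$, because for large $k$ the map $y'\mapsto F(1^k0^\omega,(y{\restriction}k)y')$ takes values in any prescribed neighbourhood of this tree. So $y\mapsto F(1^\omega,y)$ witnesses the chain.

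Suppose that $f$ witnesses the chain, and put $F(1^\omega,y)=f(y)$. If the first $0$ of $z$ is at position $k$, take the greatest $k'\le k$ such that $y{\restriction}k$ determines the $k'$-prefix of $f(y)$. Let $N$ be the corresponding neighbourhood, and let $F(z,y)$ be the value at $y$ of a fixed witness for the chain $(Y_0\cap N,Y_1\cap N)$. The map $F$ is continuous because $f$ is uniformly continuous.
\end{proof}

\begin{prop}\label{prop:compute}
The chains of at most three types, the squares of context types, and the nesting pairs are computable in exponential time from an automaton for $L$.
\end{prop}

\begin{proof}
Call a language \emph{small} if we can compute, in exponential time, an automaton for it with polynomially many priorities. All types and all sets from Definition~\ref{def:nest} are small. Indeed, fix the profile of the result and, where needed, a profile for the plugged trees. The condition is then a conjunction of polynomially many statements that a certain kind of run does or does not exist, and of a fixed regular condition on ports. It is recognised by an alternating parity automaton of polynomial size. Such an automaton is equivalent to a non-deterministic one with exponentially many states and polynomially many priorities~\cite{MS95}. It remains to take a union over profiles of the result.

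By Proposition~\ref{prop:chain}, whether at most three small languages form a chain is decided by a game with $n\le2$ and an exponential arena. To turn it into a parity game, remember for each $j$ the greatest priority of the entry $[j,j]$ since the last reset at most $j$. On a reset $j$, emit this value increased by $(n-j)c$, where $c$ is an even number exceeding all priorities. A parity game with exponentially many positions and polynomially many priorities can be solved in exponential time.

Consequently, when $Y_0,Y_1$ are small, we can compute a safety automaton of exponential size for the set $K$ of Lemma~\ref{lem:square}. Intersecting with it preserves smallness, so squares are decided in exponential time as well. There are exponentially many tuples to test.
\end{proof}

\section{Effective characterisations of $\BC2$ and $\bd3$}\label{sec:main}

\begin{thm}\label{thm:main}
Let $L$ be a regular tree language. Consider the following identities in $(H_L,V_L)$:
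\begin{align}
uvw&=uw&&\text{if $u,w$ are idempotent and}\label{eq:I}\\*
&&&\text{$(u,v,w)$ or $(w,v,u)$ is a chain;}\notag\\
(u_1w_1^\sharp)^\sharp u_0w_0^\infty&=(u_1w_1^\sharp)^\infty&&\text{if $(u_0,u_1;w_0,w_1)$ is a square;}\label{eq:II}\\
e^\sharp g&=e^\infty&&\text{if $(e,g)$ is nesting.}\label{eq:III}
\end{align}
Then $L\in\bd3$ if and only if \eqref{eq:II} and \eqref{eq:III} hold, and $L\in\BC2$ if and only if all three identities hold.
\end{thm}

\begin{cor}
Membership in $\BC2$ and membership in $\bd3$ are \EXP-complete for languages given by non-deterministic parity automata.
\end{cor}

\begin{proof}
The upper bound follows from Proposition~\ref{prop:compute}. For the lower bound we reduce universality of tree automata, which is \EXP-hard~\cite{Sei90}. Fix a regular language $K\notin\bd3$~\cite{Sku93}. For a regular language $M$, the set $\{t\mid t.\dL\in M\text{ or }t.\dR\in K\}$ contains all trees if $M$ does, and is outside $\bd3$ otherwise.
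\end{proof}

\subsection{Overview of the proof}
In Subsection~\ref{ssec:nec} we turn a violation of each identity into a continuous reduction. For the converse we start from winning strategies of Alternator in games with many rows. In Subsections~\ref{ssec:pointers} and~\ref{ssec:ladders} we concentrate their alternation on a single finite branch. This is the only place where the two classes are treated differently, and the only use of~\eqref{eq:I}. Ramsey's theorem then provides two rows that behave alike on this branch. Depending on how they do so, we obtain a square (Subsection~\ref{ssec:C1}) or a nesting pair (Subsection~\ref{ssec:C2}), and the identities contradict the alternation.

\subsection{The identities are necessary}\label{ssec:nec}

\subsubsection*{The case when \eqref{eq:I} is violated}
Suppose that $(w,v,u)$ is a chain, that $u,w$ are idempotent, and that $uvw\ne uw$. Fix $n$. For $i=1,\dots,n$, take the chain with entries indexed by $0,\dots,2n$ that has $v$ at index $2i-1$, has $w$ before it, and has $u$ after it. Multiply these chains coordinatewise in the order $i=1,\dots,n$, with a constant $u$ in front and a constant $w$ at the end. The result is the chain $(uw,uvw,uw,\dots,uw)$. If instead $(u,v,w)$ is a chain, reverse the order of the indices.

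Apply an environment that distinguishes $uw$ from $uvw$. It follows that every alternating sequence $(L,L\cp,L,\dots)$ is a chain, so $L\notin\BC2$ by Lemma~\ref{lem:sieve}.

\medskip
In each of the next two cases we build a continuous map that sends a $\bs3$-complete set into the left-hand side of the identity, and its complement into the right-hand side. If the two sides differ, then a multicontext that distinguishes them shows that $L$ or $L\cp$ is $\bs3$-hard. Hence $L\notin\bd3$, and in particular $L\notin\BC2$.

\subsubsection*{The case when \eqref{eq:II} is violated}
Let $F$ witness the square. The \emph{group of} $z\in2^\omega$ is the list consisting of $z$ and then $\sharp$ copies of $0^\omega$. Given $(z_s)_s$, form a sequence $(\zeta_k)_k$ by writing $\sharp+1$ groups of $1^\omega$, and then $\sharp$ groups of $z_s$ for each $s$ in turn. Call $k$ live if $\zeta_k=1^\omega$. The number of indices between two consecutive live ones is a positive multiple of $\sharp$.

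By (B2) choose $\eta_k\in2^\omega$, depending continuously on the input, with $\liminf\eta_k=0$ if and only if no $k'>k$ is live. Output the tree $F(\zeta_0,\eta_0)F(\zeta_1,\eta_1)\cdots$. Outside $\mathsf{Fin}$ its type is $(u_1w_1^\sharp)^\infty$, by Lemma~\ref{lem:subst}. On $\mathsf{Fin}$ there are $c\sharp+1$ live indices for some $c\ge1$, and the type is $(u_1w_1^\sharp)^{c\sharp}u_0w_0^\infty$, as required.

\subsubsection*{The case when \eqref{eq:III} is violated}
Let $F$ witness the square in Definition~\ref{def:nest}, and let $G$ witness the chain $(h_0,h_1)$. Given $(y_l)_l$, we build a tree in steps $\tau=0,1,\dots$ by running copies of $F$ and $G$. We begin with one copy of $F$ in the root; it has \emph{generation} $0$. Every other copy sits in a port produced by its parent, and belongs to the next generation. A copy is \emph{alive} at a given step if it is a copy of $F$, and no $\blacksquare$ has yet been produced in its port or in the port of any of its ancestors.

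At step $\tau$, each copy of $F$ reads the next bit of its argument $z$, namely $1$ if it is alive and $0$ otherwise. Each copy of $F$ or $G$ reads $y_l(\tau)$ as the next bit of its argument $y$, where $l$ is the generation of its nearest alive ancestor, possibly itself. It then produces the longest $k$-prefix of its value, with $k\le\tau$, that is determined by the bits it has read. In each new port we start a copy of $F$ if the parent is alive, and a copy of $G$ otherwise. The root of a template is not a port, so this defines a complete tree over $A$, continuously in the input.

Consider a copy that is eventually not alive. Let $l$ be the generation of its nearest ancestor that is alive forever, and let $i=\liminf y_l$. If it is a copy of $G$, it produces a tree of type $h_i$. If it is a copy of $F$, it produces a template in $Y_i$. The same holds for all its descendants, and only finitely many of them are copies of $F$. By induction and Lemma~\ref{lem:subst}, its whole subtree has type $h_i$.

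A copy of generation $l$ that is alive forever produces a template in $X_i$, where $i=\liminf y_l$. We have just seen that its dead ports are filled with trees of type $h_i$. If $i=0$, its subtree has type $g$. If $i=1$, it yields a context of type $e$ whose port holds the next copy that is alive forever. So the output has type $e^l g$ if $l$ is the least index with $\liminf y_l=0$, and type $e^\infty$ if there is no such index. Finally, precede the input by $\sharp$ copies of $1^\omega$ and repeat each $y_l$ exactly $\sharp$ times. Then $\mathsf{Some}$ is mapped into $e^\sharp g$, and its complement into $e^\infty$.

\subsection{The identities are sufficient --- pointers}\label{ssec:pointers}
Types are regular languages. So there is an automaton that guesses and verifies the type of every subtree, and stores it in its state. Fix such an automaton. Each $\lang(q)$ is contained in a single type, and for each $h\in H_L$ we have a state $s_h$ with $\lang(s_h)=h$.

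If every two distinct types are separable by a set from some Boolean algebra, then $L$ belongs to this algebra. By Lemma~\ref{lem:sieve} and Propositions~\ref{prop:chain} and~\ref{prop:per}, the rest of Theorem~\ref{thm:main} therefore follows from the next statement.

\begin{prop}\label{prop:suff}
Let $h\ne h'$ be tree types, and let $\bar s_n=(s_h,s_{h'},s_h,\dots)$ have length $n+1$. Assume one of the following:
\begin{enumerate}
\item[(A)] Alternator wins $\Gp(\bar s_n)$ for all $n\ge1$;
\item[(B)] Alternator wins $\G(\bar s_n)$ for all $n\ge1$, and \eqref{eq:I} holds.
\end{enumerate}
Then \eqref{eq:II} or \eqref{eq:III} is violated.
\end{prop}

Fix a finite-memory winning strategy of Alternator in one of these games. By Lemma~\ref{lem:eval} every entry of every configuration accepts some tree. From now on $\gamma[j,m]$ also denotes the type of the trees accepted from this entry. If $a$ is the letter of $\gamma$, then
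\begin{equation}\label{eq:local}
\gamma[j,m]=a(\gamma_\dL[j,m],\gamma_\dR[j,m]).
\end{equation}

\begin{lem}\label{lem:entries}
Let $\gamma$ be a configuration.
\begin{enumerate}
\item If $j\le m_0\le\dots\le m_r$, then $(\gamma[j,m_0],\dots,\gamma[j,m_r])$ is a chain.
\item If $i\le j\le m_0\le m_1$ and $i\le k_0\le k_1$, then $(\gamma[j,m_0],\gamma[j,m_1];\gamma[i,k_0],\gamma[i,k_1])$ is a square.
\end{enumerate}
\end{lem}

\begin{proof}
Use Lemma~\ref{lem:eval}. For the first item, map $x$ to $T_\gamma(j\,m_{x(0)}m_{x(1)}\cdots)$. For the second, feed $T_\gamma$ with $j$, and then with $m_{y(\tau)}$ as long as $z(\tau)=1$. At the first $0$ of $z$ insert $i$, and from then on continue with $k_{y(\tau)}$.
\end{proof}

A \emph{history} is a finite sequence of moves from a given configuration. It is an \emph{$\ell$-history} if all its resets are at least $\ell$; such a history never overwrites row $\ell$. The \emph{value at $[j,m]$} of a move $(d,x)$ from $\gamma$ is the context type $a(\Box,\gamma_\dR[j,m])$ if $d=\dL$, and $a(\gamma_\dL[j,m],\Box)$ if $d=\dR$. Choosing one entry for each move of a history and multiplying the values gives an element of $V_L^1$. If an $\ell$-history leads from $\gamma$ to $\gamma'$, and $v$ is obtained by choosing $[\ell,m]$ for all its moves, then \eqref{eq:local} gives
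\begin{equation}\label{eq:path}
\gamma[\ell,m]=v\cdot\gamma'[\ell,m].
\end{equation}

A pointer traces a branch that is responsible for a difference between two neighbouring columns. Formally, a \emph{pointer} has a row $\ell$, a column $m$ with $\ell<m<n$, and a parameter $c\in V_L^1$. It runs along $\ell$-histories. While \emph{active}, it stores a type $v\in V_L^1$ such that the current configuration $\gamma$ satisfies
\begin{equation}\label{eq:pointer}
cv\cdot\gamma[\ell,m]\ne cv\cdot\gamma[\ell,m+1].
\end{equation}
It can be started, with $v=1$, wherever this holds. By~\eqref{eq:local}, the first and the last of the types
\[
cv\cdot a(\gamma_\dL[\ell,m],\gamma_\dR[\ell,m]),\quad
cv\cdot a(\gamma_\dL[\ell,m{+}1],\gamma_\dR[\ell,m]),\quad
cv\cdot a(\gamma_\dL[\ell,m{+}1],\gamma_\dR[\ell,m{+}1])
\]
differ. If the first two differ, the pointer \emph{points} to $\dL$ and its \emph{side column} is $\mu=m$. Otherwise it points to $\dR$ and its side column is $\mu=m+1$.

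After a move in the pointed direction, the pointer multiplies $v$ on the right by the value of this move at $[\ell,\mu]$. This preserves~\eqref{eq:pointer}. After a move in the other direction, it becomes \emph{passive with column} $\mu$ and remains so forever. A history \emph{follows} the pointer if the pointer stays active along it.

\begin{lem}\label{lem:split}
Assume~\eqref{eq:I}. There is a number $B$, depending only on $L$, with the following property. If pointers with a common row $\ell$ and distinct even columns are started at the beginning of an $\ell$-history, then there are fewer than $B$ moves at which one of them becomes passive.
\end{lem}

\begin{proof}
Suppose that pointers $1,\dots,B$, with columns $m_1,\dots,m_B$, become passive in this order at distinct moves. Cut the history into segments $1,\dots,B$, where segment $k$ ends with the move at which pointer $k$ becomes passive, and discard the rest.

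Pointer $k$ assigns to each move an entry $[\ell,\mu]$ with $\mu\in\{m_k,m_k+1\}$, as follows. Before the last move of segment $k$ we use its side column. After this move we use its passive column. At this move we consider both options, and mark them by $-$ and $+$. The two resulting products over the whole history are different. Indeed, multiply them by $c$ on the left, and apply them to the entry of the final configuration in row $\ell$ and the passive column. By~\eqref{eq:path} we get two neighbouring types among the three displayed above, and they differ by the choice of the pointed direction.

For $i<j$, let $X(i,j;k)$ be the product over segments $i+1,\dots,j$ with the entries assigned by pointer $k$. It has two versions $X^\pm(i,j;k)$ if $i<k\le j$. Colour each triple $i<j<k$ by $X(i,j;k)$, by $X(j,k;i)$, and by the relative order of $m_i,m_j,m_k$. For large $B$, Ramsey's theorem gives $b_0<\dots<b_4$ all of whose triples have the same colour. The columns $m_{b_0},\dots,m_{b_4}$ are then monotone. Let $u,w$ be the first two components of the colour. They are idempotent: for instance,
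\[
u=X(b_0,b_2;b_3)=X(b_0,b_1;b_3)X(b_1,b_2;b_3)=uu.
\]

Put $v^\pm=X^\pm(b_1,b_3;b_2)$. The types $w=X(b_1,b_3;b_0)$, $v^\pm$, and $u=X(b_1,b_3;b_4)$ are products over the same moves. At every move the three columns used are ordered like $m_{b_0},m_{b_2},m_{b_4}$. By Lemma~\ref{lem:entries}(1), $(w,v^\pm,u)$ or $(u,v^\pm,w)$ is a chain. So $uv^-w=uw=uv^+w$ by~\eqref{eq:I}. But $uv^\pm w=X^\pm(b_0,b_4;b_2)$. Hence the two products of pointer $b_2$ over the whole history are equal, a contradiction.
\end{proof}

\subsection{Ladders}\label{ssec:ladders}

\begin{defi}
A \emph{ladder} of length $N$ consists of rows $\ell_0<\dots<\ell_{N-1}$, configurations $\gamma_0,\dots,\gamma_N$, histories $S_\alpha$ from $\gamma_\alpha$ to $\gamma_{\alpha+1}$, and pointers $\pi_\alpha$ with row $\ell_\alpha$ started in $\gamma_\alpha$, such that:
\begin{enumerate}
\item[(L1)] $S_\alpha$ is a non-empty $\ell_\alpha$-history that follows $\pi_\alpha$. We write $f_\alpha\in V_L$ for the type stored at its end.
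\item[(L2)] Every $\ell_\alpha$-history that extends $S_\alpha$ and follows $\pi_\alpha$ can be prolonged to one with the same properties that ends in $\gamma_{\alpha+1}$ with stored type $f_\alpha$.
\item[(L3)] Consecutive types in the sequence $\val_\alpha=f_0\cdots f_{\alpha-1}\cdot\gamma_\alpha[\ell_\alpha,\ell_\alpha]$ are different.
\end{enumerate}
\end{defi}

\begin{lem}\label{lem:ladder}
Assume (A) or (B). For every $N$, if $n$ is large enough then the strategy has a ladder of length $N$.
\end{lem}

\begin{proof}
Before stage $\alpha$ of the construction we have $\gamma_\alpha$, $\ell_\alpha$, and $c_\alpha=f_0\cdots f_{\alpha-1}$. We also have a set $M_\alpha$ of even columns $m$ such that $\ell_\alpha<m<n$ and $c_\alpha\gamma_\alpha[\ell_\alpha,m]\ne c_\alpha\gamma_\alpha[\ell_\alpha,m+1]$. We begin with the initial configuration, with $\ell_0=0$, and with all even $m$ strictly between $0$ and $n$.

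Start a pointer with row $\ell_\alpha$ and parameter $c_\alpha$ for each column in $M_\alpha$. Suppose that some $\ell_\alpha$-history follows all the remaining pointers and leads to a configuration in which they point in different directions. Play it, make one more move, with reset $n$, in a direction chosen by at least half of them, and discard the others. Repeat this for as long as possible. Under (B) it happens fewer than $B$ times, by Lemma~\ref{lem:split}. Under (A) it never happens, since periodicity makes all the pointers behave identically; in this case put $B=0$.

From now on the remaining pointers always agree on the direction. Consider the finite graph whose vertices record a configuration and their stored types, and whose edges are the moves in the common direction with resets at least $\ell_\alpha$. Walk to a bottom strongly connected component, and make one more move there, with reset $\ell_\alpha$. This completes $S_\alpha$.

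Let $f_\alpha$ be a most frequent stored type, and let $M'$ be the set of columns of the pointers that store it. Put $m=\min M'$ and let $\pi_\alpha$ be the pointer with column $m$. Conditions (L1) and (L2) hold by construction. The last reset has copied row $\ell_\alpha$ to all later rows. So \eqref{eq:pointer} gives
\[
c_{\alpha+1}\gamma_{\alpha+1}[m,m]\ne c_{\alpha+1}\gamma_{\alpha+1}[m+1,m+1],
\]
and we can choose $\ell_{\alpha+1}\in\{m,m+1\}$ with $\val_{\alpha+1}\ne\val_\alpha$. For the same reason $M_{\alpha+1}=M'\setminus\{m\}$ satisfies the invariant. Since $|M_{\alpha+1}|\ge|M_\alpha|/(2^B|V_L|)-1$, a large $n$ allows $N$ stages.
\end{proof}

\subsection{Case distinction}
Fix a ladder. For $\alpha\le\beta$ put $S_{\alpha,\beta}=S_\alpha\cdots S_{\beta-1}$ and $e_{\alpha,\beta}=f_\alpha\cdots f_{\beta-1}$. Note that $S_{\alpha,\beta}$ is an $\ell_\alpha$-history. Let $W$ be a part of an $\ell_\alpha$-history that follows $\pi_\alpha$. We write $[W]^0_\alpha$ for the product of the values of its moves at $[\ell_\alpha,\ell_\alpha]$. We write $[W]^1_\alpha$ for the product of their values at $[\ell_\alpha,\mu]$, where $\mu$ is the current side column of $\pi_\alpha$. For example, $[S_\alpha]^1_\alpha=f_\alpha$.

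The \emph{colour} of a pair $\alpha<\beta$ consists of:
\begin{itemize}
\item the types $f_\alpha$, $e_{\alpha,\beta}$, and $\gamma_\beta[\ell_\alpha,\ell_\alpha]$;
\item whether $\pi_\alpha$ is active after $S_{\alpha,\beta}$;
\item if it is active, the types $[S_{\alpha,\beta}]^1_\alpha$ and $[S_{\alpha+1,\beta}]^0_\alpha$;
\item if it is passive with column $\mu$, the type $\gamma_\beta[\ell_\alpha,\mu]$.
\end{itemize}
The number of colours depends only on $L$. A triple is \emph{homogeneous} if its three pairs have the same colour.

\begin{prop}\label{prop:hom}
Assume \eqref{eq:II} and \eqref{eq:III}. Let $\alpha<\beta<\delta$ be homogeneous, and put $e=e_{\alpha,\beta}$ and $g=\gamma_\beta[\ell_\beta,\ell_\beta]$. Then $eg=e^\infty$.
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:suff} from Proposition~\ref{prop:hom}]
Suppose that both identities hold. By Lemma~\ref{lem:ladder} and Ramsey's theorem, some ladder has a triple such that both $(\alpha,\beta,\delta)$ and $(\alpha+1,\beta+1,\delta+1)$ are homogeneous. Then $f_\alpha=f_\beta$, and Proposition~\ref{prop:hom} applied to both triples gives
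\[
\val_{\beta+1}=e_{0,\alpha}f_\alpha(e_{\alpha+1,\beta}f_\beta)^\infty=e_{0,\alpha}(f_\alpha e_{\alpha+1,\beta})^\infty=\val_\beta.
\]
This contradicts (L3).
\end{proof}

It remains to prove Proposition~\ref{prop:hom}. Homogeneity gives $e=e_{\beta,\delta}=e_{\alpha,\delta}$, so $e$ is idempotent. There are two cases: the common colour says that the pointer is active (C1), or that it is passive (C2).

\subsection{Case (C1) --- the pointers stay on the ladder}\label{ssec:C1}
Put $W=S_{\alpha+1,\beta}$, $W'=S_{\beta,\delta}$, and $p=e_{\alpha+1,\beta}$, so that $e=f_\alpha p$. Extend $S_{\alpha,\beta}$ by one move that follows $\pi_\alpha$ and has reset $\ell_\alpha$, and then apply (L2). We get an $\ell_\alpha$-history $Z$ from $\gamma_\beta$ to $\gamma_{\alpha+1}$ that contains the reset $\ell_\alpha$, such that $S_{\alpha,\beta}Z$ follows $\pi_\alpha$ and
\begin{equation}\label{eq:return}
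[S_{\alpha,\beta}]^1_\alpha\,[Z]^1_\alpha=f_\alpha.
\end{equation}
For $i=0,1$ define
\[
u_i=p\,[W']^i_\beta\,[Z]^i_\alpha,\qquad w_i=[WW']^i_\alpha\,[Z]^i_\alpha.
\]
Recall that $p$ is the product of the types $[S_\varepsilon]^1_\varepsilon$ for $\alpha<\varepsilon<\beta$. So all four types are products of values of the same list of moves, namely those of $W$, $W'$, and $Z$. It does not matter that $W'$ ends in $\gamma_\delta$ while $Z$ starts in $\gamma_\beta$.

At each move, $w_0$ and $w_1$ use row $\ell_\alpha$, while $u_0$ and $u_1$ use a common row at least $\ell_\alpha$. In each of the two pairs, the column used for index $0$ is at most the column used for index $1$. So Lemma~\ref{lem:entries}(2) gives a square for the side subtree of each move. Plugging the witnesses into one fixed path shows that $(u_0,u_1;w_0,w_1)$ is a square.

By homogeneity $[S_{\beta,\delta}]^1_\beta=[S_{\alpha,\delta}]^1_\alpha=[S_{\alpha,\beta}]^1_\alpha$. Hence \eqref{eq:return} gives $u_1=pf_\alpha$ and $f_\alpha w_1=f_\alpha$. In particular $u_1w_1^\sharp=pf_\alpha$.

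By homogeneity $[WW']^0_\alpha=[W]^0_\alpha$, so $w_0=[WZ]^0_\alpha$. The history $WZ$ is a loop at $\gamma_{\alpha+1}$ whose least reset is $\ell_\alpha$. Alternator wins the play that repeats it forever, so the entries $[\ell_\alpha,\ell_\alpha]$ along this play satisfy the parity condition. Attach to this branch side subtrees accepted from the corresponding entries $[\ell_\alpha,\ell_\alpha]$. The resulting tree shows that $w_0^\infty=\gamma_{\alpha+1}[\ell_\alpha,\ell_\alpha]$. Now \eqref{eq:path} and homogeneity give
\[
u_0w_0^\infty=p\,[W']^0_\beta\cdot\gamma_\beta[\ell_\alpha,\ell_\alpha]=p\,[W']^0_\beta\cdot\gamma_\delta[\ell_\beta,\ell_\beta]=pg.
\]
Identity~\eqref{eq:II} therefore reads $(pf_\alpha)^\sharp pg=(pf_\alpha)^\infty$. Multiplying by $f_\alpha$ on the left gives $e^{\sharp+1}g=e^\infty$, that is, $eg=e^\infty$.

\subsection{Case (C2) --- the pointers leave the ladder}\label{ssec:C2}
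Let $\mu$ be the passive column of $\pi_\alpha$ after $S_{\alpha,\beta}$, and hence also after $S_{\alpha,\delta}$. Let $\mu'$ be the passive column of $\pi_\beta$ after $S_{\beta,\delta}$. By homogeneity we can define
\begin{equation}\label{eq:merge}
\begin{aligned}
h_0&=\gamma_\beta[\ell_\alpha,\ell_\alpha]=\gamma_\delta[\ell_\alpha,\ell_\alpha]=\gamma_\delta[\ell_\beta,\ell_\beta],\\
h_1&=\gamma_\beta[\ell_\alpha,\mu]=\gamma_\delta[\ell_\alpha,\mu]=\gamma_\delta[\ell_\beta,\mu'].
\end{aligned}
\end{equation}
The pair $(h_0,h_1)$ is a chain by Lemma~\ref{lem:entries}(1). We show that it witnesses that $(e,g)$ is nesting. Then \eqref{eq:III} gives $eg=e^\sharp g=e^\infty$.

\subsubsection*{Construction of $F(z,y)$}
We grow a finite binary tree whose edges carry resets. Each node thus determines a history from $\gamma_\beta$ and a configuration, and each inner node is labelled by the letter of its configuration. Some leaves are declared ports and are never extended; the other leaves are \emph{free}. As long as all resets are at least $\ell_\beta$, we can run $\pi_\beta$ along every branch. It is then active in exactly one leaf, which we call the \emph{active leaf}.

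To \emph{expand} a leaf with $x$ means to add both of its children, with reset $x$. To \emph{attach} a history at a leaf means to add the nodes of this history and their siblings, with reset $n$ on the edges to the siblings.

An \emph{opening} is performed when the active leaf has configuration $\gamma_{\beta+1}$ and stored type $f_\beta$. We attach $S_{\beta+1,\delta}$ there and declare its last node the \emph{current port}. This node has configuration $\gamma_\delta$, and $\pi_\beta$ is passive in it with column $\mu'$. In particular the active leaf is never a port. We then give each free leaf a \emph{target} entry:
\begin{itemize}
\item a sibling just created for a move of $S_\varepsilon$, where $\beta<\varepsilon<\delta$, gets $[\ell_\varepsilon,k]$, with $k$ the side column of $\pi_\varepsilon$ at this move of the ladder;
\item in every other free leaf $\pi_\beta$ is passive with some column $k$, and the leaf gets $[\ell_\beta,k]$.
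\end{itemize}
The \emph{schedule} of a leaf with target $[j,k]$ is to expand it and its descendants, level by level, with the resets $j,k,k,\dots$. If the schedule is never interrupted, then by Lemma~\ref{lem:eval} the leaf grows into a tree whose type is the entry $[j,k]$ of its configuration.

We begin by attaching $S_\beta$ at the root and performing an opening. For $\tau=0,1,\dots$, as long as $z(\tau)=1$, we proceed as follows.
\begin{itemize}
\item If $y(\tau)=1$, advance all schedules by one level, and write one more level of $\Box$ in the current port.
\item If $y(\tau)=0$, make the current port dead by filling the rest of its subtree with $\blacksquare$. Expand all free leaves with $\ell_\beta$. Using (L2), attach at the active leaf a history that follows $\pi_\beta$ and returns to $\gamma_{\beta+1}$ with stored type $f_\beta$. Perform an opening.
\end{itemize}
All resets used so far are at least $\ell_\beta$. At the first $\tau$ with $z(\tau)=0$, make the current port dead and expand all free leaves with $\ell_\alpha$. At each later step $\tau$, expand all free leaves with $\ell_\alpha$ if $y(\tau)=0$, and with $\mu$ if $y(\tau)=1$. The limit is a template $F(z,y)$ that depends continuously on $(z,y)$.

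\subsubsection*{Verification}
Suppose that $z\ne1^\omega$. Let $i=\liminf y$, and put $k=\ell_\alpha$ if $i=0$ and $k=\mu$ if $i=1$. Consider the finite tree built before the first $0$ of $z$. By Lemma~\ref{lem:eval}, each of its free leaves grows into a tree whose type is the entry $[\ell_\alpha,k]$ of that leaf. In each port this entry is $h_i$, by~\eqref{eq:merge}. Row $\ell_\alpha$ is not overwritten in the finite tree. So by~\eqref{eq:local}, putting $h_i$ in all ports yields $\gamma_\beta[\ell_\alpha,k]=h_i$. Thus $F(z,y)\in Y_i$.

Suppose that $z=1^\omega$ and $\liminf y=0$. Then all ports are dead. On every infinite branch that avoids the ports, all resets are at least $\ell_\beta$ and infinitely many are equal to $\ell_\beta$. So the states in the entries $[\ell_\beta,\ell_\beta]$ form a run that is accepting on these branches. In each port put a tree accepted from the state of this run; its type is $h_0$ by~\eqref{eq:merge}. The result is accepted from the state $\gamma_\beta[\ell_\beta,\ell_\beta]$, so its type is $g$. Thus $F(z,y)\in X_0$.

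Suppose that $z=1^\omega$ and $\liminf y=1$. Then there is a last opening, and its port is the only live one. The history of this port is $R\,S_{\beta+1,\delta}$, where $R$ follows $\pi_\beta$ and $[R]^1_\beta=f_\beta$. By the choice of targets, the moves of $S_{\beta+1,\delta}$ together with their side subtrees form a context of type $e_{\beta+1,\delta}$.

Consider now the side subtree of a move of $R$, and let $k$ be the side column of $\pi_\beta$ at this move. The pointer is passive with column $k$ throughout this subtree. Look at the part of the subtree built before the last opening. Its free leaves have target $[\ell_\beta,k]$. If it contains a dead port, then $k=\mu'$, and the entry $[\ell_\beta,k]$ of this port is $h_1$ by~\eqref{eq:merge}. So once $h_1$ is put in the dead ports, \eqref{eq:local} shows that the type of the side subtree is the entry $[\ell_\beta,k]$ of its root. Hence $R$ contributes $[R]^1_\beta=f_\beta$, and the whole context has type $f_\beta e_{\beta+1,\delta}=e$. Thus $F(z,y)\in X_1$.

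This completes the proofs of Proposition~\ref{prop:hom} and Theorem~\ref{thm:main}.

\section{Undecidability of separation and of the higher levels}\label{sec:undec}

\subsection{Separation by Boolean combinations of open sets}

\begin{prop}\label{prop:machine}
Given a deterministic two-counter machine $\mathcal M$, one can compute disjoint regular languages $K_0,K_1\in\bs2$ with the following properties.
\begin{enumerate}
\item If $\mathcal M$ halts from empty counters, then there is a bounded function $\lambda\colon\Tr\to\omega$ such that all sets $\{t\mid\lambda(t)\ge k\}$ are open, and $\lambda(t)\equiv i\pmod2$ for $t\in K_i$.
\item Otherwise, for each $n$ there is a continuous $f_n\colon2^\omega\to\Tr$ such that $f_n(\zeta)\in K_{k\bmod2}$ whenever $\zeta$ contains exactly $k\le n$ ones.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{A program with tokens.} We first turn $\mathcal M$ into a program that moves tokens between a \emph{pool} and three other boxes. Besides a final label $\mathsf{stop}$, it has instructions $p=(a,b,p',p'')$ with the following meaning: if box $a$ is empty, go to $p'$; otherwise move one token from $a$ to $b$ and go to $p''$.

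Two boxes hold the counters of $\mathcal M$, and the third is incremented before every simulated step. Decrements return a token to the pool. Increments take a token from the pool, and go to $\mathsf{stop}$ if the pool is empty; this is the only way to stop. When $\mathcal M$ halts, the program empties the three boxes into the pool and starts again.

If $\mathcal M$ halts, then the program started with sufficiently many tokens in the pool never stops. If $\mathcal M$ does not halt, then the program stops from every configuration. Indeed, an endless simulation exhausts the pool, and after at most two restarts the simulation begins with empty counters.

\emph{The languages.} A \emph{skeleton} is a finite tree whose root is labelled by the initial instruction, whose leaves are labelled $\mathsf{stop}$, and whose other nodes are labelled by instructions. A node labelled $p=(a,b,p',p'')$ is of one of two kinds:
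\begin{itemize}
\item a \emph{test node} has one child, labelled $p'$;
\item a \emph{transfer node} has a \emph{success} child labelled $p''$ and a \emph{retry} child labelled $p$, and carries a colour in $\{0,1\}$.
\end{itemize}
Each transfer node is also equipped with a word in $2^\omega$, its \emph{dial}. We code a skeleton with dials by a tree in which the skeleton occupies a finite prefix, each dial is written along a branch, and all other labels are ignored.

Such a tree belongs to $K_i$ if the following top-down walk of one token succeeds on all branches of the skeleton. The token starts in the pool. At a test node it must not be in $a$, and it stays in its box. A transfer node \emph{selects} the token if its dial contains exactly one $1$. In this case the colour of the node must be $i$ and the token must be in $a$. It then passes to the success child in box $b$, and to the retry child in an additional box, the \emph{bin}, which no instruction mentions. A token that is not selected stays in its box in both children.

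The languages $K_i$ are regular. For a fixed skeleton, membership of $t$ depends only on the vector $c(t)$ that lists the numbers of ones in the dials, capped at $2$. We call a vector \emph{$i$-good} if it gives membership in $K_i$. In particular $K_i$ is a countable union of sets from $\BC1$, so $K_i\in\bs2$.

\emph{Item 1 and disjointness.} Fix a skeleton and vectors $c_1\le\dots\le c_n$, ordered coordinatewise, such that $c_k$ is $(k\bmod2)$-good. Let token $k$ walk according to $c_k$. The tokens selected at a transfer node form an interval of numbers of the same parity, so there is at most one. Descend from the root, taking the success child when a token is selected and the retry child otherwise. At each test node on this path, box $a$ is empty. The path is therefore a run of the program with $n$ tokens, with some idle steps, and it ends in $\mathsf{stop}$.

A tree $t\in K_0\cap K_1$ would give such a run for $c_1=c_2=c(t)$, in which no token ever leaves the pool. This run cannot stop, so $K_0\cap K_1=\emptyset$.

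If $\mathcal M$ halts, then $n$ is bounded independently of the skeleton. Let $\lambda(t)$ be the greatest length, possibly $0$, of a sequence as above with all vectors at most $c(t)$. Put $\lambda(t)=0$ if $t$ codes no skeleton. The sets $\{t\mid\lambda(t)\ge k\}$ are open, because all trees $t'$ near a code $t$ have the same skeleton and satisfy $c(t')\ge c(t)$. If $t\in K_i$ and $\lambda(t)\not\equiv i\pmod 2$, then $c(t)$ could be appended to a longest sequence, which is impossible.

\emph{Item 2.} Put tokens $0,\dots,n$ in the pool, and build a skeleton from the root while keeping track of their boxes. At an instruction whose box $a$ is empty, create a test node. Otherwise pick a token $k$ in $a$ and create a transfer node of colour $k\bmod2$. Move this token to $b$ in the success child, and to the bin in the retry child.

A branch contains at most $n+1$ retries, and after the last of them it is a run of the program. So all branches end, and the skeleton is finite by K\"onig's lemma. Define $f_n(\zeta)$ by filling in the dials while reading $\zeta$. The dial of a node at which token $k$ was picked receives its first $1$ when $k$ ones have been read, and its second $1$ when $k+1$ ones have been read. If $\zeta$ has exactly $k$ ones, then the walk on $f_n(\zeta)$ is that of token $k$, and it succeeds for $i=k\bmod2$.
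\end{proof}

\begin{cor}\label{cor:sep}
It is undecidable whether two disjoint regular tree languages in $\bs2$ are separable by a set in $\BC1$.
\end{cor}

\begin{proof}
If $\mathcal M$ halts, then $\{t\mid\lambda(t)\text{ is even}\}$ is such a separator. Suppose that $\mathcal M$ does not halt and that a Boolean combination of $r$ open sets separates $K_0$ from $K_1$. Take $n>r$ and $\zeta_0=0^\omega$. Obtain $\zeta_{k+1}$ from $\zeta_k$ by adding a $1$ so late that each of the $r$ open sets containing $f_n(\zeta_k)$ also contains $f_n(\zeta_{k+1})$. These trees alternate between $K_0$ and $K_1$. So the family of open sets containing them grows strictly $n$ times, a contradiction.
\end{proof}

\subsection{The classes $\BC n$ and $\bd{n+1}$ for $n\ge3$}
Since $\bp n\subseteq\BC n\subseteq\bd{n+1}$, the next theorem implies the second item of Theorem~\ref{thm:intro}.

\begin{thm}
Let $3\le n<\omega$. Given $\mathcal M$, one can compute a regular language $L_n$ that belongs to $\bp n$ if $\mathcal M$ halts, and is $\bp{n+1}$-hard otherwise.
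\end{thm}

\begin{proof}
We use trees that code, in a standard way, families $(y_\nu,t_\nu)$ indexed by $\nu\in\{0,1\}^*$, where $y_\nu\in2^\omega$ and $t_\nu\in\Tr$. Write $\preceq$ for the prefix order. Call $\nu$ \emph{inner} if $\liminf y_{\nu'}=1$ for all $\nu'\preceq\nu$; this is a $\bs2$ condition. A \emph{border} node is a minimal node that is not inner. Define two regular languages:
\begin{itemize}
\item $P$: for every border node $\nu$, every $i\in\{0,1\}$, and every $\nu'\succeq\nu i$, we have $t_{\nu'}\in K_i$;
\item $Y$: for some $\nu$, all nodes $\nu'\succeq\nu$ are inner.
\end{itemize}
Note that $P\in\bp3$. Put $M=P\setminus Y$.

Suppose that $\mathcal M$ halts. Let $\Lambda(\nu)=\max\{\lambda(t_{\nu'})\mid\nu'\succeq\nu\}$. This value is bounded and does not increase along branches, and each condition $\Lambda(\nu)\ge k$ is open. Hence the set
\[
Y'=\{t\mid\text{some inner $\nu$ satisfies }\Lambda(\nu')=\Lambda(\nu)\text{ for all }\nu'\succeq\nu\}
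\]
is in $\bs3$. We have $Y\subseteq Y'$: in a subtree consisting of inner nodes, choose a node that minimises $\Lambda$. We also have $P\cap Y'\subseteq Y$. Indeed, an inner node with a descendant that is not inner has a border descendant $\nu$, and on $P$ the number $\Lambda(\nu0)$ is even while $\Lambda(\nu1)$ is odd. So $M=P\setminus Y'\in\bp3$.

Suppose that $\mathcal M$ does not halt. We reduce $\mathsf{Fin}$ to $M$. Given $(z_s)_s$, replace $z_0$ by $1^\omega$, and call $s$ live if $z_s=1^\omega$. By (B2), choose $y_\nu$ continuously so that $\liminf y_\nu=1$ if and only if some $s>|\nu|$ is live.

For $\nu=b_0\cdots b_{k-1}$ with $k\ge1$, let $s$ be the greatest live number below $k$. While reading the input, our guess for $s$ changes at most $k-1$ times. So we can continuously produce a word $\zeta_\nu$ that has at most $k$ ones, and whose number of ones has parity $b_s$. Put $t_\nu=f_k(\zeta_\nu)\in K_{b_s}$, and use a fixed tree for the empty word $\nu$.

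If infinitely many numbers are live, then all nodes are inner and the output is in $Y$. If $s$ is the greatest live number, then the border nodes are exactly those of depth $s$, and the output is in $P\setminus Y$. So $M$ is $\bs3$-hard.

Finally, for a regular language $X$, the power $X^\omega$ is represented by the regular language of trees $t$ with $t.\dR^k\dL\in X$ for all $k$. Put $L_3=M^\omega$ and $L_{n+1}=(L_n\cp)^\omega$. If $\mathcal M$ halts, then $L_n\in\bp n$ by induction. Otherwise $L_n$ is $\bp{n+1}$-hard by (B4).
\end{proof}

\section{Conclusions}

Together with~\cite{BCPS19}, our results show that for finite $n\ge1$ the classes $\BC n$ and $\bd{n+1}$ have effective characterisations exactly when $n\le2$. On both decidable levels, a single identity about products of contexts marks the difference between the two classes. The new ingredient on the second level is Identity~\eqref{eq:III}, in which the branch that carries the complexity is itself found only in the limit.

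\subsection{Limitations}
The relations used in Theorem~\ref{thm:main} are computed from an automaton for $L$. They cannot be recovered from the multiplication tables of $(H_L,V_L)$, since by \cite[Subsection~7.1]{BCPS19} a $\bp2$ language and a non-Borel language may have the same tables.

\subsection{Further work}
Every language in $\bd3$ occupies a countable level of the difference hierarchy over $\bs2$. Theorem~\ref{thm:main} decides whether this level is finite. We have not determined whether it can be computed when it is infinite.

\end{document}
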